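\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\score}{\mathrm{sc}}
\newcommand{\fin}{\begin{flushright}$\Box$\end{flushright}}

\newtheorem{ass}{Assumption}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{A.\arabic{lemma}}
\numberwithin{equation}{section}

\title{Distinguishing two-colour sceneries in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
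\maketitle

\begin{abstract}
A random walk on $\ZZ^d$ reports the colours of the sites it visits, but not its position. Benjamini and Kesten proved in 1996 that, for $d\le 2$, this record distinguishes any given two-colour scenery from almost every other one. We prove the same in every dimension $d\ge3$. The result holds for symmetric walks with bounded steps, at any level of observation noise, and for every random scenery of finite energy, including Gibbs fields at any positive temperature. We also show that $t$ observations carry information of order $t$ about the scenery, and that an observer who knows the scenery can locate the walker with a mean square error that stays bounded in time. The proof uses an idea from the shifted curves model: averaging randomly shifted noisy observations estimates a convolution, without any estimation of the shifts.
\end{abstract}

\section{Introduction}

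\subsection{Model and objectives}

A \emph{scenery} is a map $\zeta:\ZZ^d\to\cC$, where $\cC$ is a finite set of colours containing $0$ and $1$. Let $S$ be a random walk on $\ZZ^d$ with $S_0=0$. The walk is hidden, and the data form the \emph{record}
\begin{equation}\label{model}
Y_s=\zeta(S_s)+\sigma W_s,\qquad s=1,2,\dots,
\end{equation}
where the $W_s$ are independent standard Gaussian variables and $\sigma\ge0$. The classical case is $\cC=\{0,1\}$ and $\sigma=0$. More general noise is allowed in Section \ref{sec:main}.

Let $P_\zeta$ be the law of the experiment in the scenery $\zeta$. Two sceneries $\xi$ and $\eta$ are \emph{distinguishable} if some tail event of the record has probability one under $P_\eta$ and probability zero under $P_\xi$. The restriction to tail events discards trivial distinctions based on the first few observations.

Benjamini and Kesten \cite{BK} considered simple random walk on $\ZZ$ and $\ZZ^2$. They proved that every fixed two-colour scenery is distinguishable from almost every scenery of independent fair bits. To our knowledge, it has remained open whether this holds in any dimension $d\ge3$.

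There is a good reason to expect a negative answer. A transient walk sees each site only a few times, and in high dimension it rarely sees a site twice. One may therefore compare (\ref{model}) with the model in which the colours are drawn afresh at each step. That model is a directed polymer in weak disorder, and the conclusion of \cite{BK} fails for it whenever $d\ge3$ (see Section \ref{sec:rates}).

We show that the answer is nevertheless positive in every dimension, and for every $\sigma$.

\subsection{Averaging and a convolution formulation}

Bigot, Gadat and Marteau \cite{BGM}, following \cite{BG}, estimate a function $f$ from noisy copies translated by hidden shifts of known density $g$. They do not align the copies. They regard each one as an observation of $f\star g$, treat the effect of the shift as a second centred noise, and average.

The same decomposition is available in (\ref{model}). Let $p_j$ be the law of $S_j$, let $\tau$ be a stopping time, and let $\mu$ be the law of $S_\tau$. Then
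\begin{equation}\label{conv}
Y_{\tau+j}=\sum_x(\mu\star p_j)(x)\,\zeta(x)+\text{centred noise}.
\end{equation}
Given $R$ independent replicates, we can estimate these convolutions for $k$ different lags $j$, each with about $\log R$ correct digits. For a random scenery and well separated lags, this gives of order $k\log R$ digits that an unrelated scenery is unlikely to reproduce.

A transient walk provides no replicates. It can be forced to return $R$ times to a site, but this has probability $e^{-cR}$, which is too high a price for those digits. Our main observation is that many sites can share the price. Suppose that the walk makes $N$ runs of length about $b^2$, returning to its starting point after each one. This has probability $b^{-O(N)}$. Each site at distance about $b$ is visited by some $Nb^{2-d}$ runs. If $N$ is a little smaller than $b^d$, the same $N$ runs therefore supply polynomially many replicates at each of $N$ well separated sites.

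The observer must also recognize the visits to these sites. For this we ask that the scenery carry, at each of them, a \emph{beacon}: a pattern of $O(\log b)$ colours that spells out an address. This too has probability $b^{-O(N)}$. The whole event costs $O(N\log b)$ in log-probability and reveals of order $kN\log b$ digits, where $k$ is as large as we like. It is very rare, but it occurs at a positive rate along the path. When $k$ is large, the digits revealed outweigh the uncertainty about where the walk goes between two occurrences.

\subsection{Previous work in scenery distinguishing and reconstruction}

The subject goes back to questions of den Hollander and Keane and of Benjamini and Kesten; see the surveys \cite{Kes,dHS}. The closest earlier work is \cite{BK}. Besides the theorem for $d\le2$, it contains examples of graphs on which typical sceneries are not distinguishable. On $\ZZ^d$ with $d\ge3$, the positive results known to us require the number of colours to be large in terms of $d$; see \cite{BK,Kes}. Some randomness in the scenery is needed, since Lindenstrauss \cite{Lin} constructed inequivalent sceneries on $\ZZ$ that cannot be distinguished.

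For recurrent walks one can try to reconstruct the scenery up to isometry. Matzinger \cite{Mat} did so on $\ZZ$ with two colours, Matzinger and Rolles \cite{MR} allowed a small rate of errors, and L\"owe and Matzinger \cite{LoM} treated $\ZZ^2$ with many colours. A transient walk misses most sites, so reconstruction from one record is impossible for $d\ge3$. The result of \cite{MPP} in these dimensions uses a branching walk.

Several of our tools have earlier sources. Stopping times triggered by recognizable patterns are standard in scenery reconstruction, and Lember and Matzinger \cite{LeM} extract fingerprints of a one-dimensional scenery from its record. The addresses of our beacons are chosen by Shannon's random coding argument. The block decomposition of the range in Lemma \ref{lem:range} is classical; see \cite{LG}. From \cite{BGM} we take the averaging principle (\ref{conv}), and not the oracle inequalities.

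\subsection{Organization of the paper}

Section \ref{sec:main} states a local test, builds from it a global test and an estimator of the position, and gives the main theorems. Section \ref{sec:rates} discusses the rate at which information accumulates. The proofs are in Section \ref{sec:proofs}, and three auxiliary lemmas are in the Appendix.

\section{Recognition of the scenery}\label{sec:main}

\subsection{Assumptions on the walk, the noise and the scenery}

The following three assumptions are in force throughout.

\begin{ass}\label{ass:walk}
We have $d\ge3$. The step distribution of $S$ is symmetric, and its support is finite and generates $\ZZ^d$.
\end{ass}

Let $D$ be the largest sup norm of a step. We use the norm $|x|=\|x\|_\infty/D$, for which steps have length at most one, and the cubes $B(x,r)=\{z\in\ZZ^d:|z-x|\le r\}$. Let $\beta>0$ be the probability that $S$ never returns to the origin.

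\begin{ass}\label{ass:noise}
Given the scenery $\zeta$ and the walk, the $Y_s$ are independent, and $Y_s$ has law $K_{\zeta(S_s)}$. The $K_\chi$, $\chi\in\cC$, are known probability measures on $\RR$, and $K_0\ne K_1$.
\end{ass}

\begin{ass}[Finite energy]\label{ass:energy}
The random scenery $\eta$ is independent of the walk. There is $\delta>0$ such that, for all $x\in\ZZ^d$ and $\chi\in\cC$,
\[
\PP\big(\eta(x)=\chi\mid\eta(z),\,z\ne x\big)\ge\delta\qquad\text{almost surely.}
\]
\end{ass}

No stationarity or mixing is required. Assumption \ref{ass:energy} covers i.i.d.\ colours with full support, and all Gibbs measures of a uniformly absolutely summable interaction, even when several phases coexist.

Choose a Borel set $E$ with $K_0(E)<K_1(E)$, and put $\alpha(\chi)=K_\chi(E)$. Our procedures use only the bits $\mathbf 1\{Y_s\in E\}$. We may therefore assume that
\begin{equation}\label{binary}
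Y_s=\mathbf 1\{U_s\le\alpha(\zeta(S_s))\},\qquad\alpha(0)<\alpha(1),
\end{equation}
where the $U_s$ are i.i.d.\ uniform on $[0,1]$ and independent of the walk and the scenery. Under $\PP$, the record $Y$ is produced in the random scenery $\eta$.

\subsection{A local test}

The central step is a test on finitely many observations. It seldom accepts the true scenery, but it accepts an unrelated one far more seldom.

\begin{prop}\label{prop:local}
Let $\kappa,H_0\ge1$. There are integers $m\ge1$ and $H\ge H_0$ with $\#B(0,2m)\le H$, and sets $\cA(\zeta)\subset\{0,1\}^m$ depending only on the restriction of $\zeta$ to $B(0,m)$, with the following property. Let $\eta$ be any scenery satisfying Assumption \ref{ass:energy} with the given $\delta$, and let $\cF$ be generated by its colours outside $B(0,m)$. Then, almost surely,
\begin{align}
\PP\big(y\in\cA(\eta)\mid\cF\big)&\le H^{-\kappa}\qquad\text{for every fixed }y\in\{0,1\}^m,\label{local-false}\\
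\PP\big((Y_1,\dots,Y_m)\in\cA(\eta)\mid\cF\big)&\ge H^{-1}.\label{local-true}
\end{align}
\end{prop}

The proposition applies also to every translate $\eta(z+\cdot)$. We use it with
\begin{equation}\label{choice}
\kappa=(2^{d+1}+1)(5d+6),\qquad H_0=\max(3D,8/\beta),
\end{equation}
and we set $\theta=H^{-4}$.

\subsection{A global test}

Given a scenery $\zeta$ and a word $y\in\{0,1\}^t$, call $(s,z)$ a \emph{match} if $0\le s\le t-m$ and
\[
(y_{s+1},\dots,y_{s+m})\in\cA(\zeta(z+\cdot)).
\]
A \emph{route} is a sequence $\gamma=(\gamma_0,\dots,\gamma_t)$ in $\ZZ^d$ with $\gamma_0=0$ and $|\gamma_{s+1}-\gamma_s|\le1$. For $0\le u\le t$, its \emph{score} $\score_u(\gamma)$ over the last $u$ steps is the largest $q$ for which there are times $t-u\le s_1<\dots<s_q$ such that every $(s_i,\gamma_{s_i})$ is a match and the cubes $B(\gamma_{s_i},m)$ are disjoint. The test accepts a word when some route has a high score:
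\[
\cT_t(\zeta)=\big\{y\in\{0,1\}^t:\ \score_t(\gamma)\ge\theta t\text{ for some route }\gamma\big\}.
\]
It depends on the law of $\eta$ only through $\delta$.

\begin{theo}\label{th:test}
There are constants $c,C>0$ such that, for all $t\ge1$,
\begin{align}
\max_{y\in\{0,1\}^t}\PP\big(y\in\cT_t(\eta)\big)&\le e^{-\theta t},\label{global-false}\\
\PP\big((Y_1,\dots,Y_t)\notin\cT_t(\eta)\big)&\le C\exp(-ct^{1/12}).\label{global-true}
\end{align}
Consequently, every fixed scenery $\xi$ is distinguishable from almost every $\eta$.
\end{theo}

Taking simple random walk, fair bits and no noise gives the theorem of \cite{BK} in all the remaining dimensions.

The law of $\eta$ may depend on $\xi$. For example, start from an arbitrary $\xi$ and, independently at each site, redraw the colour uniformly with some small positive probability. Theorem \ref{th:test} shows that the result is almost surely distinguishable from $\xi$.

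\subsection{Estimation of the position}

Suppose now that the scenery is known, and that we want to estimate $S_t$ from $Y_1,\dots,Y_t$. Define the \emph{defect} of a route by
\[
\Delta(\gamma)=\max\{u\in\{1,\dots,t\}:\ \score_u(\gamma)<\theta u\},\qquad\max\emptyset=0.
\]
Let $\hat\gamma$ be a route of smallest defect, with a fixed rule for ties, and put $\hat S_t=\hat\gamma_t$.

\begin{theo}\label{th:track}
There are constants $c,C>0$ such that, for all $t\ge1$ and $r\ge0$,
\[
\PP\big(|\hat S_t-S_t|>r\big)\le C\exp(-cr^{1/12}).
\]
In particular, $\sup_t\EE|\hat S_t-S_t|^2<\infty$.
\end{theo}

Thus there is no critical dimension and no critical noise level beyond which the walker is lost. The exponent $1/12$ has not been optimized. The constants produced by the proof are far too poor for practical use.

\section{Rates of information}\label{sec:rates}

Let $I_t$ be the mutual information between $\eta$ and $(Y_1,\dots,Y_t)$. The record depends on $\eta$ only through the $t$ colours visited, so $I_t\le t\log\#\cC$. In the other direction, the event $\{(Y_1,\dots,Y_t)\in\cT_t(\eta)\}$ has probability $1-o(1)$ under the joint law, and at most $e^{-\theta t}$ under the product of the marginals. The data processing inequality gives $I_t\ge(1-o(1))\theta t-\log2$. We have obtained the following.

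\begin{coro}
The mutual information $I_t$ is of exact order $t$ as $t\to\infty$.
\end{coro}

The same two inequalities show that no test which accepts the true record with probability at least $1/2$ can have a superlinear exponent in (\ref{global-false}).

It is essential that the scenery does not change with time. Let $S$ be simple random walk, and suppose instead that $Y_s=\eta(s,S_s)$, with i.i.d.\ fair bits $\eta(s,x)$. We recall the second moment computation for directed polymers \cite{IS,Bol}. The density $Z_t^\eta$ of the first $t$ observations with respect to the fair coin measure $\nu$ satisfies
\[
\EE\int(Z_t^\eta)^2\,d\nu=\EE\,2^{\#\{1\le s\le t:\,S_s=S'_s\}},
\]
where $S'$ is an independent copy of $S$. For $d\ge3$ the return probability is less than $1/2$, so this is bounded in $t$. Hence the infinite record has a density $Z^\eta$ with $\EE Z^\eta=1$. For two independent sceneries, $\EE\int Z^\xi Z^\eta\,d\nu=1$, so with positive probability their records are not mutually singular. The repeated visits of a transient walk to the same sites, however infrequent, change the answer.

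\section{Proofs}\label{sec:proofs}

Let $\LL$ be the group of sites that can be reached in an even number of steps. It contains $2\ZZ^d$. We use the local limit theorem in the following form \cite[Section 2.1]{LL}: there is a positive multiple $g$ of a nondegenerate centred Gaussian density such that
\begin{equation}\label{lclt}
\big|p_j(x)-j^{-d/2}g(x/\sqrt j)\big|\le Cj^{-d/2-1}\qquad(j\ge2\text{ even},\ x\in\LL).
\end{equation}
We write $\mathbf e=(D,0,\dots,0)$, so that $|\mathbf e|=1$.

\bigskip\noindent
\textbf{Proof of Proposition \ref{prop:local}.} We fix the scales and define the test. We then prove (\ref{local-false}), analyse the test on independent runs, and deduce (\ref{local-true}).

\medskip\noindent
\emph{Step 1: scales.} Let $h$ be the integer of Lemma \ref{lem:beacon} and put $Q=h^{20d^2}$. Let $k$ be an integer, to be chosen at the end. All inequalities below are asserted for $\ell$ large enough, given $k$. The constants $c,C,C_0$ depend on neither $k$ nor $\ell$.

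Lemma \ref{lem:beacon} provides an even window length $w\le C\ell$, a set $\Sigma\subset B(0,w)$ of at most $C\ell$ sites, a colouring of $\Sigma$ for each address $v\in\{1,\dots,Q\}^\ell$, and a decoder $\dec$. Put
\[
n=h^\ell,\quad N=n^{6d^2},\quad b=4n^{6d+3},\quad T=2b^2,\quad m=N(T+T^2),\quad\varepsilon=n^{-4d}.
\]
There are $Q^\ell=n^{20d^2}$ addresses. Define radii and lags by
\[
r_a=2n^2\ell^a\quad(1\le a\le k+1),\qquad j_a=r_a^2\quad(1\le a\le k).
\]
Then $3w\le r_1$, $r_{k+1}\le n^3$ and $b^2+w+j_k\le T$.

Let $x_1,\dots,x_N$ be the points of $4Dn^3\{1,\dots,n^{6d}\}^d$. They lie in $\LL\cap B(0,b)$. The cubes $B(x_i,n^3)$ are disjoint and contained in $B(0,m)$.

\medskip\noindent
\emph{Step 2: the test.} Cut a word $y\in\{0,1\}^m$ into $N$ rounds of length $T+T^2$. The first $T$ letters of a round form a \emph{run}, and the other letters are ignored. Time is counted from the start of each run.

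For an address $v$ and a run, let $\tau(v)$ be the first even $s\in[w,b^2+w]$ at which the last $w$ letters are decoded as $v$. Put $\tau(v)=\infty$ if there is no such $s$. Let $\hat M_a(v)$ be the average of the letters in position $\tau(v)+j_a$, over the runs with $\tau(v)<\infty$. An empty average is $0$. These numbers depend on $y$ only.

We compare them with convolutions computed from a scenery $\zeta$. For a single walk from the origin, let $\tau_i(v)$ be the first even $s\in[w,b^2+w]$ such that
\[
|S_s-x_i|\le2w\qquad\text{and}\qquad\dec(Y_{s-w+1},\dots,Y_s)=v,
\]
and $\infty$ if there is none. Let $\mu_{i,v}$ be the law of $S_{\tau_i(v)}$ under $P_\zeta$ given $\tau_i(v)<\infty$. If this event is null, let $\mu_{i,v}$ be the point mass at $x_i$. The measure $\mu_{i,v}$ is carried by $\LL\cap B(x_i,2w)$. A window ending in $B(x_i,2w)$ lies in $B(x_i,3w)$, so
\begin{equation}\label{mu-local}
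\mu_{i,v}\text{ depends on }\zeta\text{ only through its restriction to }B(x_i,3w).
\end{equation}
Set
\[
M_{i,a}(v,\zeta)=\sum_{x\in B(x_i,r_{a+1})}(\mu_{i,v}\star p_{j_a})(x)\,\alpha(\zeta(x)).
\]
We declare that $y\in\cA(\zeta)$ if there are addresses $v_1,\dots,v_N$ such that
\begin{equation}\label{accept}
\big|\hat M_a(v_i)-M_{i,a}(v_i,\zeta)\big|\le\varepsilon\qquad(1\le i\le N,\ 1\le a\le k).
\end{equation}

\medskip\noindent
\emph{Step 3: a fixed word is seldom accepted.} Fix $y$ and $v_1,\dots,v_N$, so that the $\hat M_a(v_i)$ are constants. Let $E_{i,a}$ be the event that the inequality of index $(i,a)$ in (\ref{accept}) holds for $\zeta=\eta$. Consider the shell
\[
A_{i,a}=B(x_i,r_{a+1})\setminus B(x_i,r_a).
\]
Condition on $\eta$ outside this shell. By (\ref{mu-local}), the weights $\lambda=\mu_{i,v_i}\star p_{j_a}$ are then fixed, and $M_{i,a}(v_i,\eta)$ is a constant plus $\sum_{x\in A_{i,a}}\lambda(x)\alpha(\eta(x))$.

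The $n$ points $z_q=x_i+(1+q/n)r_a\mathbf e$, $1\le q\le n$, belong to $A_{i,a}\cap\LL$. Since $g$ is Lipschitz and $w/r_a\le Cn^{-2}$, (\ref{lclt}) gives
\[
\big|r_a^d\lambda(z_q)-g((1+q/n)\mathbf e)\big|\le Cn^{-2}.
\]
The derivative of $u\mapsto g(u\mathbf e)$ is negative and bounded away from zero on $[1,2]$. The weights $\lambda(z_q)$ therefore differ pairwise by at least $cr_a^{-d}/n\ge cn^{-3d-1}$, which is much larger than $\varepsilon$. By Lemma \ref{lem:anti}, the conditional probability of $E_{i,a}$ is at most $C/n\le n^{-1/2}$.

Order the pairs $(i,a)$ lexicographically. The events preceding $E_{i,a}$, and those of $\cF$, are determined by $\eta$ outside $A_{i,a}$. The bounds can thus be multiplied. Summing over the addresses, we get
\begin{equation}\label{false-k}
\PP\big(y\in\cA(\eta)\mid\cF\big)\le n^{20d^2N}\,n^{-kN/2}.
\end{equation}

\medskip\noindent
\emph{Step 4: independent runs.} Let $\Sigma^*=\bigcup_i(x_i+\Sigma)$, and fix arbitrary colours outside $\Sigma^*$. We claim that $\Sigma^*$ can be coloured so that $N$ \emph{independent} runs from the origin are accepted with probability at least $1/2$.

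Draw independent uniform addresses $V_1,\dots,V_N$. Colour $x_i+\Sigma$ with the beacon of address $V_i$, and call the resulting scenery $\zeta$. It suffices to prove that (\ref{accept}) holds for $v_i=V_i$ with probability at least $1/2$, averaged over the addresses.

We first exclude false readings. If $|S_s-x_i|>2w$, the window ending at time $s$ avoids $x_i+\Sigma$. The address decoded from it is then a function of the walk, the variables $U$ and the $V_{i'}$ with $i'\ne i$. It equals $V_i$ with conditional probability $Q^{-\ell}$. A union bound over beacons, runs and times shows that
\begin{equation}\label{nofalse}
\tau(V_i)=\tau_i(V_i)\qquad\text{for every $i$ and in every run,}
\end{equation}
except with probability at most $N^2TQ^{-\ell}=32\,n^{-8d^2+12d+6}\le1/4$.

Next, condition on the addresses only, and count the true readings. By (\ref{lclt}), the expected number of visits to $x_i$ at even times up to $b^2$ is at least $cb^{2-d}$. As $\sum_jp_j(0)<\infty$, the probability of at least one such visit is also at least $cb^{2-d}$. After the first such visit, the next $w$ letters are decoded as $V_i$ with probability at least $1/n$, by Lemma \ref{lem:beacon}. The number of runs with $\tau_i(V_i)<\infty$ is therefore binomial, with mean at least
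\[
cNb^{2-d}/n\ge c'n^{9d+5}\ge2n^{9d}.
\]
It is at least $n^{9d}$ except with probability $\exp(-n^{9d}/4)$.

Given the set of these runs, the strong Markov property shows that their letters in position $\tau_i(V_i)+j_a$ are i.i.d., with mean
\[
\sum_{x\in\ZZ^d}(\mu_{i,V_i}\star p_{j_a})(x)\,\alpha(\zeta(x)).
\]
This is (\ref{conv}). By Hoeffding's inequality, the mean differs from $M_{i,a}(V_i,\zeta)$ by at most
\[
\PP\big(|S_{j_a}|>\ell r_a-2w\big)\le Ce^{-c\ell^2}\le\varepsilon/2.
\]
By the same inequality, an average of at least $n^{9d}$ such letters is within $\varepsilon/2$ of its mean, except with probability $2\exp(-n^d/2)$. Summed over the $kN$ pairs $(i,a)$, these exceptional probabilities total at most $1/4$. On the event (\ref{nofalse}), the averages just considered are the $\hat M_a(V_i)$. The claim follows.

\medskip\noindent
\emph{Step 5: a single walk.} By (\ref{lclt}), we have $p_{T^2}(x)\ge cT^{-d}$ for all $x\in\LL\cap B(0,T)$. So whatever happens in a run started at the origin, the walk is back at the origin at the end of the round with probability at least $cT^{-d}$. For any scenery $\zeta$ and any $y^1,\dots,y^N\in\{0,1\}^T$, the Markov property gives
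\[
P_\zeta\big(\text{the runs of }(Y_1,\dots,Y_m)\text{ are }y^1,\dots,y^N\big)\ge(cT^{-d})^N\prod_{q=1}^NP_\zeta\big((Y_1,\dots,Y_T)=y^q\big).
\]
Given $\eta$ outside $\Sigma^*$, the colouring found in Step 4 has probability at least $\delta^{\#\Sigma^*}\ge\delta^{C\ell N}$. Hence
\[
\PP\big((Y_1,\dots,Y_m)\in\cA(\eta)\mid\cF\big)\ge\tfrac12\,\delta^{C\ell N}(cT^{-d})^N\ge n^{-C_0N}
\]
for an integer $C_0\ge1$ that does not depend on $k$.

Set $H=n^{C_0N}$, which gives (\ref{local-true}). Choose $k\ge2(\kappa C_0+20d^2)$, so that (\ref{false-k}) gives (\ref{local-false}). Finally, $m$ is bounded by a fixed power of $n$. Hence $H\ge\max(H_0,\#B(0,2m))$ for large $\ell$.
\fin

From now on $m$, $H$ and $\theta$ are fixed as in (\ref{choice}), and constants may depend on them.

\bigskip\noindent
\textbf{Proof of Theorem \ref{th:test}.} We begin by counting the ways in which a route can score. Fix a pair $(s_0,z_0)$ and an integer $u\ge1$, and put $q=\lceil\theta u\rceil$. Call \emph{chain} a sequence $(s_i,z_i)_{1\le i\le q}$ such that the cubes $B(z_i,m)$, $1\le i\le q$, are disjoint and
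\[
s_0\le s_1<\dots<s_q\le s_0+u,\qquad|z_i-z_{i-1}|\le s_i-s_{i-1}.
\]
The times can be chosen in at most $\binom{u+1}q\le(2eH^4)^q$ ways. Given the times, the arithmetic--geometric mean inequality bounds the number of choices of the sites by
\[
\prod_{i=1}^q\big(2D(s_i-s_{i-1})+1\big)^d\le(2Du/q+1)^{dq}\le(3DH^4)^{dq}.
\]
As $H\ge\max(3D,8)$, we conclude that
\begin{equation}\label{count}
\text{there are at most }H^{(5d+5)q}\text{ chains.}
\end{equation}

Fix $y$, and take $(s_0,z_0)=(0,0)$ and $u=t$. If $y\in\cT_t(\eta)$, some chain consists of matches. The cubes of a chain are disjoint, so $q$ applications of (\ref{local-false}) bound the probability of this by $H^{-\kappa q}$ for each chain. By (\ref{count}), the total is at most $H^{-q}\le e^{-\theta t}$. This proves (\ref{global-false}).

We next show that the true path scores well:
\begin{equation}\label{truescore}
\PP\big(\score_u(S)<\theta u\big)\le C\exp(-cu^{1/12})\qquad(1\le u\le t).
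\end{equation}
We may assume that $u\ge2m$. Put $\sigma_1=t-u$. Let $\sigma_{i+1}$ be the first time after $\sigma_i$ at which the walk is at distance more than $2m$ from all of $S_{\sigma_1},\dots,S_{\sigma_i}$. These are finite stopping times of the walk alone, and $\sigma_{i+1}>\sigma_i+m$. Say that trial $i$ succeeds if
\[
(Y_{\sigma_i+1},\dots,Y_{\sigma_i+m})\in\cA(\eta(S_{\sigma_i}+\cdot)).
\]
This event involves the scenery only in $B(S_{\sigma_i},m)$, and these cubes are disjoint.

Condition on $(S,U)$ up to time $\sigma_i$ and on $\eta$ outside $B(S_{\sigma_i},m)$. This determines the outcomes of the earlier trials. Since $(S,U)$ is independent of $\eta$, (\ref{local-true}) shows that trial $i$ succeeds with conditional probability at least $1/H$. The successes therefore dominate independent Bernoulli variables of parameter $1/H$. Except with probability $e^{-cu}$, at least $u/(2H^3)\ge\theta u$ of the first $\lceil u/H^2\rceil$ trials succeed.

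The cubes $B(S_{\sigma_i},2m)$ with $\sigma_i\le t-m$ cover all sites visited during $[t-u,t-m]$. By Lemma \ref{lem:range}, there are at least $\beta u/8$ such sites, except with probability $C\exp(-cu^{1/12})$. In that case at least $\beta u/(8H)\ge u/H^2$ trials start by time $t-m$. This proves (\ref{truescore}), and (\ref{global-true}) is the case $u=t$.

For the last assertion, let $\cT^0(\zeta)$ be the set of infinite binary words whose first $t$ letters belong to $\cT_t(\zeta)$ for all large $t$. Let $\cT(\zeta)$ be the set of words that differ from some element of $\cT^0(\zeta)$ in finitely many places. This is a tail event. By (\ref{global-true}) and the Borel--Cantelli lemma, $P_\eta(Y\in\cT(\eta))=1$ for almost every $\eta$.

A fixed word $y$ has countably many finite modifications, so (\ref{global-false}) gives $\PP(y\in\cT(\eta))=0$. Integrate this over the law of the record in $\xi$. By Fubini's theorem, $P_\xi(Y\in\cT(\eta))=0$ for almost every $\eta$.
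\fin

\noindent
\textbf{Proof of Theorem \ref{th:track}.} Let $r\ge1$ be an integer. Since the true path is a route, summing (\ref{truescore}) over $u\ge r$ gives
\begin{equation}\label{defect}
\PP\big(\Delta(\hat\gamma)\ge r\big)\le\PP\big(\Delta(S)\ge r\big)\le C\exp(-cr^{1/12}).
\end{equation}

Suppose that $\Delta(\hat\gamma)<r$ and $|\hat S_t-S_t|>2m+2r$. Let $s_0-1$ be the last time $s\le t$ at which $|\hat\gamma_s-S_s|\le2m$. It exists because both routes start at the origin. Put $u=t-s_0$ and $z_0=\hat\gamma_{s_0}$. The distance between the routes changes by at most $2$ per step, so $u\ge r$ and $|z_0-S_{s_0}|\le2m+2$. As $u>\Delta(\hat\gamma)$, we have $\score_u(\hat\gamma)\ge\theta u$. Hence there is a chain of $q=\lceil\theta u\rceil$ matches, issued from $(s_0,z_0)$, with
\begin{equation}\label{away}
|z_i-S_{s_i}|>2m\qquad(1\le i\le q).
\end{equation}

To bound the probability of such a chain, condition on $(S,U)$ and fix a chain satisfying (\ref{away}). Its $i$th window $(Y_{s_i+1},\dots,Y_{s_i+m})$ is a function of the colours in $B(S_{s_i},m)$. This cube misses $B(z_i,m)$. It meets at most $2^d$ of the disjoint cubes $B(z_j,m)$, because each cube that it meets contains one of its corners.

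Join $i$ and $j$ by an edge whenever $B(S_{s_i},m)$ meets $B(z_j,m)$. The resulting graph has no loops and at most $2^dq$ edges. By Tur\'an's theorem it has an independent set $I$ with $\#I\ge q/(2^{d+1}+1)$. Given $\eta$ outside $\bigcup_{i\in I}B(z_i,m)$, the windows indexed by $I$ are fixed words. By (\ref{local-false}) and (\ref{choice}), the chain consists of matches with probability at most
\[
H^{-\kappa\#I}\le H^{-(5d+6)q}.
\]
We sum over the chains using (\ref{count}), over the boundedly many possible $z_0$, and over $u\ge r$. This gives
\[
\PP\big(\Delta(\hat\gamma)<r,\ |\hat S_t-S_t|>2m+2r\big)\le C\sum_{u\ge r}e^{-\theta u}.
\]
Together with (\ref{defect}), this proves the theorem after a change of constants.
\fin

\section*{Appendix}

\begin{lemma}[Beacons]\label{lem:beacon}
There is an integer $h\ge2$, depending only on the step distribution, with the following property. For every $Q\ge2$ there is $C$ such that, for every $\ell\ge1$, one can find
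\begin{itemize}
\item an even integer $w\le C\ell$ and a set $\Sigma\subset B(0,w)$ with $\#\Sigma\le C\ell$,
\item colourings $\omega_v:\Sigma\to\{0,1\}$, indexed by $v\in\{1,\dots,Q\}^\ell$,
\item a map $\dec:\{0,1\}^w\to\{1,\dots,Q\}^\ell$,
\end{itemize}
such that $P_\zeta(\dec(Y_1,\dots,Y_w)=v)\ge h^{-\ell}$ whenever $\zeta$ agrees with $\omega_v$ on $\Sigma$.
\end{lemma}

\noindent
PROOF. For an integer $\rho$, start the walk in $B(0,\rho)$. Consider the event that it stays in $B(0,3\rho)$ up to time $\rho^2$ and is in $B(7\rho\mathbf e,\rho)$ at time $2\rho^2$. By Donsker's theorem and compactness of the set of rescaled starting points, there is an integer $h$ such that this event has probability at least $2/h$, for all large $\rho$ and all starting points. This $h$ does not depend on $Q$.

For $1\le q\le Q$, let $\zeta_q$ be the scenery equal to $1$ where the first coordinate is congruent to one of $0,\dots,q-1$ modulo $Q$, and to $0$ elsewhere. The first coordinate of $S$ modulo $Q$ is an irreducible finite Markov chain with uniform invariant law. In $\zeta_q$, the average of the record therefore converges to
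\[
\alpha(0)+(\alpha(1)-\alpha(0))\,q/Q.
\]
These $Q$ limits are distinct. Decode a block of $2\rho^2$ letters as the $q$ whose limit is nearest to the average of the first $\rho^2$ letters. Fix $\rho\ge4$ so large that the bound of the first paragraph holds and that, in each $\zeta_q$ and from every starting point, the decoding error has probability at most $1/h$.

Let $w=2\rho^2\ell$, and let $\Sigma$ be the union of the disjoint cubes $B(7\rho(i-1)\mathbf e,3\rho)$, $1\le i\le\ell$. Let $\omega_v$ agree with $\zeta_{v_i}$ on the $i$th cube, and let $\dec$ decode the $\ell$ blocks in turn. Suppose that block $i$ starts within distance $\rho$ of the $i$th centre. As long as the walk stays in the $i$th cube, (\ref{binary}) gives the same letters as in $\zeta_{v_i}$. So with probability at least $2/h-1/h$, the block is decoded as $v_i$ and ends within distance $\rho$ of $7\rho i\,\mathbf e$. The Markov property completes the proof.
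\fin

\begin{lemma}[Anti-concentration]\label{lem:anti}
Let $A\subset\ZZ^d$ be finite, and condition on $\eta$ outside $A$. Let $\lambda:A\to\RR$ and $M\in\RR$ be determined by the conditioning. Suppose that $z_1,\dots,z_n\in A$ satisfy
\[
(\alpha(1)-\alpha(0))\,|\lambda(z_q)-\lambda(z_{q'})|>4\varepsilon\qquad(q\ne q').
\]
Then the event $E=\{|\sum_{x\in A}\lambda(x)\alpha(\eta(x))-M|\le\varepsilon\}$ has conditional probability at most $\#\cC/(\delta n)$.
\end{lemma}

\noindent
PROOF. Let $\nu$ be the conditional law of the colours in $A$. By Assumption \ref{ass:energy}, almost surely $\nu(\omega')\ge\delta\nu(\omega)$ whenever $\omega$ and $\omega'$ differ at one site.

Fix $\chi\in\cC$, and choose $\chi'\in\{0,1\}$ with $|\alpha(\chi')-\alpha(\chi)|\ge(\alpha(1)-\alpha(0))/2$. On $E\cap\{\eta(z_q)=\chi\}$, changing the colour of $z_q$ to $\chi'$ is injective. It moves the sum to within $\varepsilon$ of $M+\lambda(z_q)(\alpha(\chi')-\alpha(\chi))$. By hypothesis, the images for different $q$ are disjoint. Hence
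\[
\sum_{q=1}^n\nu\big(E\cap\{\eta(z_q)=\chi\}\big)\le1/\delta.
\]
Summing over $\chi$ gives $n\,\nu(E)\le\#\cC/\delta$.
\fin

\begin{lemma}[Range]\label{lem:range}
There are $c,C>0$ such that, for all $u\ge1$,
\[
\PP\big(\#\{S_0,\dots,S_u\}<\beta u/4\big)\le C\exp(-cu^{1/12}).
\]
\end{lemma}

\noindent
PROOF. We may take $u$ large. Put $L=\lfloor u^{3/4}\rfloor$ and $q=\lfloor u/L\rfloor$. For $1\le i\le q$, let $R_i=\{S_s:(i-1)L<s\le iL\}$. Then
\begin{equation}\label{blocks}
\#\bigcup_iR_i=\sum_i\#R_i-\sum_i\#\Big(R_i\cap\bigcup_{j>i}R_j\Big).
\end{equation}
The variables $\#R_i$ are i.i.d.\ and at most $L$. Counting last visits shows that their mean is at least $\beta L$. By Hoeffding's inequality, the first sum in (\ref{blocks}) is at least $\beta qL/2$, except with probability $\exp(-\beta^2q/2)$.

Reverse time at $iL$. Each term of the second sum is then stochastically dominated by
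\[
J=\#\{(s,s')\in\{0,\dots,u\}^2:S_s=S'_{s'}\},
\]
where $S'$ is an independent copy of $S$. Let $G=\sum_{s\le u}p_s$, and let $\Lambda(x)$ be the number of visits of $S$ to $x$ up to time $u$. Ordering the visit times gives
\[
\EE\prod_{i=1}^r\Lambda(x_i)\le\sum_\pi\prod_{i=1}^rG(x_{\pi(i)}-x_{\pi(i-1)}),
\]
where $\pi$ runs over the permutations of $\{1,\dots,r\}$ and $x_{\pi(0)}=0$. Square this, apply the Cauchy--Schwarz inequality, and sum over $x_1,\dots,x_r$. Since $p_s(0)\le C(1+s)^{-3/2}$, we find
\[
\EE J^r\le(r!)^2\Big(\sum_xG(x)^2\Big)^r=(r!)^2\Big(\sum_{s,s'\le u}p_{s+s'}(0)\Big)^r\le(Cr^2\sqrt u)^r.
\]
Markov's inequality with $r=\lfloor cu^{1/12}\rfloor$ and $c$ small gives $\PP(J>u^{2/3})\le e^{-r}$. So the second sum in (\ref{blocks}) is at most $qu^{2/3}=o(u)$, except with probability $qe^{-r}$. As $qL\sim u$, the lemma follows.
\fin

\end{document}
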